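\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand\R{\mathbf{R}}
\newcommand\E{\mathbf{E}}
\newcommand\m{\mathbf{m}}
\newcommand\B{\mathcal{B}}
\newcommand\N{\mathcal{N}}
\newcommand\eps{\varepsilon}
\newcommand\Fav{\operatorname{Fav}}
\newcommand\Hv{\operatorname{Heavy}}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[A scale-free multiscale projection theorem]{A multiscale Besicovitch--Federer projection theorem with scale-free Lipschitz constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

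\begin{abstract}
Tao's quantitative Besicovitch projection theorem bounds the Favard length of a planar set whose length is controlled at $N$ separated ranges of scales, provided that at each such scale $r$ the set nearly avoids the Lipschitz graphs of constant $1/r$. This constant causes tower-type losses in applications. We replace it by one that does not depend on the scales, and retain a power decay in $N$. The theorem holds in all dimensions and codimensions and for arbitrary sequences of scales, and it assumes neither Ahlfors regularity nor finite measure. The exponent depends only on the dimension; we do not determine its best value.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The multiscale projection theorem}

We shall prove a version of the main theorem of Tao \cite{tao} with a much weaker unrectifiability hypothesis. Some definitions are needed first.

Fix integers $1\le k<d$ and put $l:=d-k$. The letters $c,C$, and the constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $d$. We write $|Y|$ for Lebesgue measure in the relevant dimension, $\N_r(Y)$ for the $r$-neighbourhood of $Y$, and $P_V$ for orthogonal projection to $V$. Balls are open.

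\begin{definition}[Favard measure]
For compact $E\subset\R^d$, let $\Fav(E)$ be the average of $|P_VE|$ over all $k$-dimensional subspaces $V$.
\end{definition}

\begin{definition}[Admissible scales]
Numbers $0<r_{n,-}\le r_{n,+}$, $1\le n\le N$, are \emph{$L$-admissible scales} for $E$ if they have the following properties.
\begin{itemize}
\item For $n<N$ we have $r_{n+1,+}\le \frac12 r_{n,-}$.
\item For $n\le N$, the infimum of $\sum\diam(D)^k$, over covers of $E$ by balls $D$ with radii in $[r_{n,-},r_{n,+}]$, is at most $L$.
\end{itemize}
\end{definition}

By the theorem of Besicovitch and Federer \cite[Ch.~18]{mattila}, a purely $k$-unrectifiable set of finite $k$-dimensional measure has Favard measure zero. Admissible scales quantify the finiteness. Tao quantified the unrectifiability by the first of the following two numbers.

\begin{definition}[Rectifiability constants]
We define
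\begin{align*}
R_E(\eps,r,M)&:=\sup \frac{|\{p\in B: p+g(p)+v\in E\text{ for some }v\in V^\perp,\ |v|\le\eps\}|}{|B|},\\
R^*_E(\eps,r,M)&:=\sup \frac{|\{p\in B: \dist(p+g(p),E)\le\eps\}|}{|B|}.
\end{align*}
Both suprema are over $k$-dimensional subspaces $V$, $M$-Lipschitz maps $g:V\to V^\perp$, and balls $B\subset V$ of diameter at least $r$.
\end{definition}

\begin{theorem}[Tao \cite{tao}]\label{taothm}
Let $d=2$, $k=1$. Let $E\subset B(0,1)$ be compact, with spherical measure at most $L$ and with $L$-admissible scales satisfying $r_{1,+}\le1$. If
$$R_E(r_{n+1,+},r_{n,-},1/r_{n,-})\le N^{-1/100}\qquad(1\le n<N),$$
then $\Fav(E)\lesssim N^{-1/100}L$.
\end{theorem}

Davey and Taylor \cite{dt} proved a nonlinear analogue. The costly feature of Theorem \ref{taothm} is the Lipschitz constant $1/r_{n,-}$. In the $j$-th generation of the four-corner Cantor set it leaves room for only about $\log_*j$ scales, where $\log_*$ is the inverse tower function.

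Later improvements assume more about the set. For self-similar sets, Fourier analysis gives a power law for the four-corner set \cite{npv} and for various relatives \cite{blv,marshall}. Marshall and Uriarte-Tuero \cite{mu} recently obtained $(\log j)^C/j$ for the four-corner set. For Ahlfors regular sets, following \cite{mo,orponen,dab1}, D\k{a}browski \cite{dab2} showed that in the plane large Favard length yields a big piece of a Lipschitz graph. The resulting decay is a negative power of a triple logarithm. These results use information at every scale and location. Admissibility gives much less: nothing is known between consecutive ranges, which may be arbitrarily far apart, and the set may look $d$-dimensional there.

\subsection{Scale-free versions}

Our main result is the following.

\begin{theorem}[Scale-free projection theorem]\label{main}
There is $c=c(d)>0$ with the following property. Let $E\subset\R^d$ be compact, with $L$-admissible scales, and let $M\ge1$, $\alpha\ge0$. If
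$$R_E(r_{n+1,+},r_{n,-},M)\le\alpha\qquad(1\le n<N),$$
then
$$\Fav(E)\lesssim(\alpha+M^{-c}+N^{-c})L.$$
\end{theorem}

With $R^*_E$ in place of $R_E$, the Lipschitz constant can even be small, and the rectifiability constant only has to stay away from its trivial bound $1$.

\begin{theorem}[Nearly flat graphs suffice]\label{flat}
There is $c=c(d)>0$ with the following property. Let $E\subset\R^d$ be compact, with $L$-admissible scales, and let $0<\eta<1$. If
\begin{equation}\label{flathyp}
R^*_E(r_{n+1,+},r_{n,-},\eta)\le1-\eta\qquad(1\le n<N),
\end{equation}
then $\Fav(E)\lesssim\eta^{-1}N^{-c}L$.
\end{theorem}

We do not assume that $E$ has finite measure, and the bound $L$ may be allowed to grow from one scale to the next.

\begin{corollary}
In Theorem \ref{flat}, replace $L$ by $L_n$ at the $n$-th range of scales. Then
$$\Fav(E)\lesssim\eta^{-1}\Big(\sum_nL_n^{-2/c}\Big)^{-c/2}.$$
In particular $\Fav(E)=0$ if there are infinitely many scales and the series diverges.
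\end{corollary}

\begin{proof}
Condition \eqref{flathyp} passes to subsequences of scales. So the $j$-th smallest of the $L_n$ is $\gtrsim\eta j^c\Fav(E)$. Now sum in $j$.
\end{proof}

\subsection{Example: separated Cantor sets}

\begin{corollary}\label{cantor}
Let $k=1$. Suppose that the compact set $E$ has $L$-admissible scales, and that for each $n$ it has a cover by balls $D$ with radii in $[r_{n,-},r_{n,+}]$ whose doubles $2D$ are disjoint. Then $\Fav(E)\lesssim N^{-c}L$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be a $\frac1{10}$-Lipschitz graph over an interval of length at least $r_{n,-}$, and use the cover with index $n+3$. The points within $r_{n+4,+}$ of $E$ lie in the balls $\frac32D$, and no $2D$ contains $\Gamma$. Suppose $\Gamma$ meets $\frac32D$, where $D$ has radius $r$. Then it spends parameter length at most $3r$ in $\frac32D$, and at least $r/3$ in $2D\setminus\frac32D$. Hence $R_E^*(r_{n+4,+},r_{n,-},\frac1{10})\le\frac9{10}$. Apply Theorem \ref{flat} to every fourth scale.
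\end{proof}

The numbers and positions of the balls are otherwise arbitrary. For the four-corner set one can take discs of radius $\frac34 4^{-n}$, so every generation now counts as a scale.

\begin{remark}
The linear dependence on $\alpha$ in Theorem \ref{main} is optimal, as a fine periodic subset of a segment shows. Power decay is also the correct type of bound in $N$: the $N$-th generation of the four-corner set has Favard length $\gtrsim(\log N)/N$ by \cite{bv}, so in the plane Theorem \ref{flat} requires $c<1$. We have not been able to decide whether every $c<1$ is allowed. Our exponent is very small and we do not compute it. Thus Theorem \ref{main}, applied with $M=N$ after discarding the first $O(\log N)$ scales, contains Theorem \ref{taothm} only up to the value of the exponent.
\end{remark}

\subsection{Organisation of the paper}

Section \ref{lip} contains three lemmas on Lipschitz graphs, and Section \ref{flatten} deduces Theorem \ref{flat} from Theorem \ref{main}. Section \ref{reduce} reduces Theorem \ref{main} to a statement about a measure whose projections are essentially bounded for a set $G$ of directions. The reduction records the first scale at which a projection becomes dense, in the spirit of the stacking argument of \cite{npv}.

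The remaining sections study the mass of thin cones, as do \cite{mo,ct,dab1,dab2}. The idea of comparing a family of cones with a narrower one by way of Lipschitz graphs comes from D\k{a}browski's propagation of good directions. We combine it with the fact that the normalised mass of a cone is a martingale as its cube of directions shrinks. Suppose that the heavy cones die out. Then either many much heavier cones appear (Section \ref{survive}), or, by Sections \ref{tilt}, \ref{create} and \ref{regen}, we can replace them at a constant cost in number and almost no cost in density. An extremal choice of cube and density in Section \ref{conclude} shows that a bounded number of replacements suffices. This is why the losses are polynomial.

\section{Three lemmas on Lipschitz graphs}\label{lip}

We write $x=(x',x'')\in\R^k\times\R^l$ and $Y':=\{x':x\in Y\}$. A number is \emph{dyadic} if it is an integer power of two. By the \emph{covering lemma} we mean Vitali's $5r$-covering lemma.

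\begin{lemma}[Extension]\label{ext}
If $|x''-y''|\le M|x'-y'|+\rho$ for all $x,y\in Y$, then there is an $O(M)$-Lipschitz $g:\R^k\to\R^l$ with $|y''-g(y')|\lesssim\rho$ on $Y$.
\end{lemma}

\begin{proof}
For non-empty $Y$, take $g_j(p):=\inf_{y\in Y}(y''_j+M|p-y'|)$.
\end{proof}

The next lemma is a form of \cite[Lemma 15.14]{mattila}, which is also used in \cite{tao}. Put $\gamma:=1/(4d)$ and
$$X(y,s):=\{x: s<|x''-y''|\le2s,\ |x'-y'|\le\gamma|x''-y''|\}.$$

\begin{lemma}[Light cones]\label{cone}
Let $\sigma$ be a finite measure, $\lambda>0$ and $0<\rho\le r$. Let $F$ be a bounded Borel set with $|x''-y''|\le r$ for $x,y\in F$. Suppose that $\sigma(X(y,s))\le\lambda s^k$ for all $y\in F$ and dyadic $s\in[\rho,r]$. Then there is a Borel set $F^*\subset F$ such that
\begin{itemize}
\item[(i)] $\sigma(F\setminus F^*)\lesssim\lambda|\N_r(F')|$;
\item[(ii)] $|x''-y''|\lesssim|x'-y'|+\rho$ for $y\in F^*$ and $x\in F$;
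\item[(iii)] $\sigma(\{x\in F:|x'-y'|\le s\})\ge\lambda s^k$ for $y\in F^*$ and $0<s\le r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F^*$ consist of the $y\in F$ that satisfy (iii) with $C\lambda$ in place of $\lambda$, where $C$ is large. The covering lemma in $\R^k$ gives (i). For $y\in F^*$ put
$$h:=\sup\{|x''-y''|:x\in F,\ |x'-y'|\le\gamma|x''-y''|/20\}.$$
To prove (ii) it suffices to show $h\le8\rho$. Suppose not, and choose a competitor $x$ with $|x''-y''|>h/2$. Let $z\in F$ satisfy $|z'-y'|\le\gamma h/20$. Then $|z''-y''|\le h$ by the definition of $h$, and $|z'-x'|\le\gamma h/10$. One of $|z''-x''|$, $|z''-y''|$ exceeds $h/4$. So $z\in X(x,s)\cup X(y,s)$ for a dyadic $s$ with $h/8<s<\min(2h,r)$. The set of such $z$ therefore has measure $O(\lambda h^k)$. This contradicts $y\in F^*$ when $C$ is large.
\end{proof}

Finally we need a quantitative Rademacher theorem. As in \cite{tao}, it comes from orthogonality. Given an interval $W=[W_-,W_+)$ of scales, call $p$ an \emph{$(\eps,W)$-smooth point} of $g$ if some linear map $T$ satisfies
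$$|g(p+h)-g(p)-Th|\le\eps(|h|+W_-)\quad\text{whenever }|h|\le W_+/\eps.$$

\begin{lemma}[Differentiation]\label{diff}
Let $g:\R^k\to\R^d$ be $1$-Lipschitz, $0<\eps<1/2$, and let $B$ be a ball of radius $r$. For any disjoint intervals $W$ with $0<2W_-\le W_+\le r$,
$$\sum_W|\{p\in B:p\text{ is not }(\eps,W)\text{-smooth}\}|\lesssim\eps^{-C}r^k.$$
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth probability density supported in the unit ball, and $\phi_s$ its dilates. Given $W$, put $s:=\eps W_-/2$, $S:=C\eps^{-2}W_+$ and $u:=g*(\phi_s-\phi_S)$. We have $|g-g*\phi_s|\le s$. For $|h|\le W_+/\eps$, the first order Taylor expansion of $g*\phi_S$ has error at most $\eps|h|/2$. Since $|\nabla u|\lesssim1$, Morrey's inequality with exponent $k+1$ gives
$$|u(p+h)-u(p)|\lesssim|h|\Big(|h|^{-k}\int_{B(p,|h|)}|\nabla u|^2\Big)^{1/(k+1)}.$$
By the maximal inequality, the non-smooth points of $B$ thus have measure $O(\eps^{-k-1}\int_{2\eps^{-1}B}|\nabla u|^2)$. In this integral we may replace $\nabla g$ by its restriction to $O(\eps^{-2})B$. The intervals $[s,S]$ have overlap $O(\log\frac1\eps)$, so
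$$\sum_W|\hat\phi(s\zeta)-\hat\phi(S\zeta)|^2\le2\sum_W\int_s^S|\partial_v\hat\phi(v\zeta)|\,dv\lesssim\log\tfrac1\eps .$$
Plancherel's theorem finishes the proof.
\end{proof}

\section{Flattening a graph}\label{flatten}

We deduce Theorem \ref{flat} from Theorem \ref{main}. Assume \eqref{flathyp} and $\Fav(E)\ge\kappa L$, where $\kappa$ is at most a small multiple of $\eta$. We shall show that $N\le\kappa^{-C}$. Since $\Fav(E)\lesssim L$, we can then take $\kappa\sim\eta\Fav(E)/L$ to finish.

Let $M$ be a large power of $1/\kappa$, let $\eps:=\kappa^2M^{-k}$, and let the integer $h$ be a large power of $1/\eps$, rounded up. Suppose that $N\ge2Mh$. Theorem \ref{main}, applied to every $h$-th scale, gives an $n$ with $R_E(r_{n+h,+},r_{n,-},M)>\kappa^2$. So there are an $M$-Lipschitz $g:V\to V^\perp$, a ball $B_0\subset V$ of diameter at least $r_{n,-}$, and $Y\subset B_0$ with $|Y|\ge\kappa^2|B_0|$, such that $\dist(p+g(p),E)\le r_{n+h,+}$ on $Y$.

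For $n<i<n+h-1$ let $W=[r_{i+1,+},r_{i,-})$. Call $p\in3B_0$ \emph{bad} for $W$ if it is not an $(\eps,W)$-smooth point of $g/M$, or if $\eps W_-<\dist(p,Y)\le2W_+$. The latter happens for $O(\log\frac1\eps)$ values of $i$. By Lemma \ref{diff} and the choice of $h$, we can fix $i$ so that the bad set has measure at most $\eps|Y|$. By Fubini's theorem there is $p_0\in Y$ such that the set $Z$ of non-bad points of $B:=B(p_0,2W_+)$ has $|B\setminus Z|\le\eps|B|$.

Comparing them on a ball of radius $W_+$, we see that the linear approximations to $g$ at two points of $Z$ differ by $O(M\eps)$ in norm. So a single linear map $T$, with $\|T\|\lesssim M$, satisfies
$$|g(p)-g(q)-T(p-q)|\lesssim M\eps(|p-q|+W_-)\qquad(p,q\in Z).$$
By Lemma \ref{ext} there is an $O(M\eps)$-Lipschitz $e:V\to V^\perp$ with $|g-T-e|\lesssim M\eps W_-$ on $Z$. Hence
\begin{equation}\label{near}
\dist(p+Tp+e(p),E)\le O(M\eps W_-)+r_{n+h,+}\le r_{i+1,+}\qquad(p\in Z).
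\end{equation}

Let $\tilde V$ be the graph of $T$, and for $x\in\tilde V$ put $\psi(x):=x+e(P_Vx)$ and $\chi:=P_{\tilde V}\psi$. The map $\chi$ differs from the identity by an $O(M\eps)$-Lipschitz map, so it is a $2$-bilipschitz bijection of $\tilde V$. Thus $\psi(\tilde V)$ is an $\eta$-Lipschitz graph over $\tilde V$. Let $\tilde B\subset\tilde V$ be the ball of radius $W_+$ about $\chi(p_0+Tp_0)$. Then $P_V\chi^{-1}(\tilde B)\subset B$, and the part of $\tilde B$ corresponding to $B\setminus Z$ has measure $O(M^k\eps|\tilde B|)<\eta|\tilde B|$. Now \eqref{near} contradicts \eqref{flathyp}.

\section{Reduction to heavy cones}\label{reduce}

For a $k\times l$ matrix $t$, put $\pi_tx:=x'+tx''$. A \emph{cube} $I$ of matrices is a half-open axis-parallel cube contained in $[-2,2]^{k\times l}$, with centre $t_I$ and side $\ell(I)$. We associate to it the coordinates and the norm
$$\Phi_Ix:=\Big(\frac{\pi_{t_I}x}{\ell(I)},x''\Big),\qquad|x|_I:=\frac1{d\,\ell(I)}\sup_{t\in I}|\pi_tx|.$$
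Then $|x|_I\sim|\Phi_Ix|$ and $|x''|\le2d|x|_I$. The balls $B_I(z,r)$ of this norm are called \emph{$I$-balls}.

Let $\nu$ be a probability measure with a continuous compactly supported density $f$. The \emph{density} of $B_I(z,r)$ is $\nu(B_I(z,r))/(\ell(I)r)^k$. If $J\subset I$ and $\ell(I)=u\ell(J)$, then
\begin{equation}\label{persist}
B_I(z,r)\subset B_J(z,ur),
\end{equation}
so the second ball has at least the density of the first. Let $D_t$ be the set of $y$ such that $\pi_ty$ lies in a ball $B\subset\R^k$, of any radius $r$, with $\nu(\pi_t^{-1}B)\ge r^k/\tau$. Here $\tau$ is the parameter of the proposition below.

\begin{definition}[Heavy cones]
For dyadic $s$ put
$$f_s(y,t):=\int_{s<|v|\le2s}f(y'-tv,y''+v)\,dv,\qquad f_s(y,I):=\frac1{|I|}\int_If_s(y,t)\,dt.$$
Let $\Hv(I,\lambda,W)$ be the set of $y$ with $f_s(y,I)\ge\lambda$ for some dyadic $s\in W$.
\end{definition}

Thus $f_s(y,\cdot)$ is a martingale under dyadic subdivision, and $\sum_sf_s(y,t)$ is the density of $\pi_t\nu$ at $\pi_ty$.

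If $t$ is uniform in $I$, the coordinates of $(t-t_I)v/(\ell(I)|v|)$ are independent, and each is a sum of independent symmetric uniform variables. Each has an even unimodal density, bounded by $d$ and supported in $[-d,d]$. At least half of its mass lies outside $[-\gamma,\gamma]$, so this density is $\gtrsim1$ on $[-\gamma,\gamma]$. It follows that, for a constant $C_0\ge1$,
\begin{equation}\label{kernel}
\begin{split}
\nu(\Phi_I^{-1}X(\Phi_Iy,s))&\lesssim(\ell(I)s)^kf_s(y,I)\\
&\le C_0\,\nu(\{x\in B_I(y,s):s<|x''-y''|\le2s\}).
\end{split}
\end{equation}

\begin{proposition}[A window without heavy cones]\label{key}
There are integers $C_2\ge C_1\ge1$ such that the following holds for all sufficiently small dyadic $\tau$, with $N_0:=\tau^{-C_1}$ and $A:=\tau^{-C_2}$. Let $\nu$ be as above, and let $\rho_0>\dots>\rho_{N_0}>0$. Call the intervals $[\rho_i,\rho_{i-1})$ \emph{windows}. Assume the following.
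\begin{itemize}
\item[(a)] For each window $W$, the support of $\nu$ is covered by finitely many Euclidean balls whose radii satisfy $r/A,Ar\in W$ and $\sum r^k\le1/\tau$.
\item[(b)] There are a cube $I_0$ of side $1/A$ and a measurable $G\subset I_0$, with $|G|\ge\tau|I_0|$, such that $\nu(D_t)\le1/N_0$ for all $t\in G$.
\end{itemize}
Then $\nu(\Hv(I_0,\tau,W))\le\tau$ for some window $W$.
\end{proposition}

In the rest of this section we derive Theorem \ref{main}. It suffices to show that $\alpha\gtrsim\kappa$ whenever $\kappa$ is a small dyadic number, $\Fav(E)\ge\kappa L$, and $M,N$ exceed a large power of $1/\kappa$. Put $\tau:=\kappa^3$ and $\mathbf T:=[0,1)^{k\times l}$. The map $\pi_t$ is the projection to $(\ker\pi_t)^\perp$ followed by an isomorphism with bounded norm and inverse. By averaging over rotations, we may therefore assume that $\int_{\mathbf T}|\pi_tE|\,dt\gtrsim\kappa L$.

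Choose finite covers $\B_n$ of $E$ by balls $D$ that meet $E$, have radii $r_D\in[r_{n,-},r_{n,+}]$, and satisfy $\sum r_D^k\le L$. Pick $z_D\in D\cap E$, and let $\mu:=\sum_{D\in\B_N}r_D^k\delta_{z_D}$.

\emph{Choice of a stretch of scales.} Put $P:=N_0/\kappa^2$ and $h:=20N_0\log_2A$; we may assume $N>Ph$. For $0\le j\le P$ let $w_j:=r_{jh+1,+}$. Let $H_j(t)$ be the union of the balls $B\subset\R^k$ of radius $r\ge w_j$ with $\pi_t\mu(B)>\kappa^{-2}r^k$. By the covering lemma, the $O(w_j)$-neighbourhood of $H_j(t)$ has measure $O(\kappa^2L)$. The $H_j(t)$ increase with $j$, so we can fix $j<P$ with
$$\int_{\mathbf T}\pi_t\mu(H_{j+1}(t)\setminus H_j(t))\,dt\le L/P.$$

\emph{Choice of a piece.} Tile $\R^d$ by cubes $Q$ of side $w_j$. Define three quantities:
\begin{itemize}
\item $e_Q(t):=|\pi_t\bigcup_{D\in\B_N:z_D\in Q}(E\cap D)|$ if $\pi_tQ\cap H_j(t)=\emptyset$, and $e_Q(t):=0$ otherwise;
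\item $u_Q(t):=\mu(Q\cap\pi_t^{-1}(H_{j+1}(t)\setminus H_j(t)))$;
\item $\lambda_Q$ is the average over $jh<n\le(j+1)h$ of $\lambda_{Q,n}:=\sum_{D\in\B_n:D\cap Q\ne\emptyset}r_D^k$.
\end{itemize}
We have $\sum_Qe_Q(t)\ge|\pi_tE|-O(\kappa^2L)$ and $\sum_Q(\mu(Q)+\lambda_Q+P\int u_Q)\lesssim L$. So for a small $c$, some $Q$ satisfies
$$\int_{\mathbf T}\big[e_Q(t)-c\kappa(\mu(Q)+\lambda_Q+Pu_Q(t))\big]\,dt>c\kappa\mu(Q).$$
Since $e_Q\lesssim\mu(Q)$, we have $\mu(Q)>0$, and the integrand is positive on a set $G_0$ with $|G_0|\gtrsim\kappa$. Dilating space, we may assume $\mu(Q)=1$. For $t\in G_0$ we then have $\pi_tQ\cap H_j(t)=\emptyset$ and
\begin{equation}\label{piece}
e_Q(t)\gtrsim\kappa(1+\lambda_Q),\qquad\lambda_Q\lesssim1/\kappa,\qquad u_Q(t)\lesssim\kappa/N_0.
\end{equation}

\emph{Verification of the hypotheses.} Put $w:=w_{j+1}$ and $\nu:=\mu|_Q*\phi_w$, where $\phi_w$ is a standard mollifier supported in $B(0,w)$. For $t\in G_0$ write $\nu=\nu_1+\nu_2$, where $\nu_2$ comes from the atoms that project into $H_{j+1}(t)$. Then $\nu_2$ has mass $u_Q(t)$, and $\pi_t\nu_1$ has density $O(\kappa^{-2})$. So each ball defining $D_t$ has $\pi_t\nu_2$-mass at least $r^k/2\tau$. The covering lemma gives $|\pi_tD_t|\lesssim\tau u_Q(t)$, and hence $\nu(D_t)\lesssim u_Q(t)$. By \eqref{piece}, $\nu(D_t)\le1/N_0$.

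Take a cube of side $1/2A$ in which $G_0$ has density $\gtrsim\kappa$. Let $I_0$ be the cube of side $1/A$ centred at a point $t_0\in G_0$ of that cube. Then (b) holds with $G:=G_0\cap I_0$.

At least half of the $n\in(jh,(j+1)h]$ have $\lambda_{Q,n}\le2\lambda_Q$. Among them choose $n_1<\dots<n_{N_0+1}$, with gaps at least $3\log_2A$. Put $\rho_0:=3Ar_{n_1,+}$, and $\rho_i:=r_{n_i+1,+}/A$ for $1\le i\le N_0$. Then $Aw\le\rho_{N_0}$. The balls $2D$, with $D\in\B_{n_i}$ meeting $Q$, verify (a) for the window $[\rho_i,\rho_{i-1})$.

\emph{Construction of the graph.} Let $W=[\rho_i,\rho_{i-1})$ be given by the proposition, and put $n:=n_i$. For each $D\in\B_n$ meeting $Q$, apply Lemma \ref{cone} to $F_D:=2D\setminus\Hv(I_0,\tau,W)$ in the coordinates $\Phi_{I_0}$. By \eqref{kernel} we may take $\sigma=A^k\nu$, $\lambda\sim\tau$, $\rho=\rho_i$ and $r=4r_D$. We obtain sets $F_D^*$ with $\nu(F_D\setminus F_D^*)\lesssim\tau r_D^k$. Their union $Z$ has $\nu(Z)\ge1-O(\kappa^2)$.

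The atoms of $\mu|_Q$ outside $\N_w(Z)$ thus have total mass $O(\kappa^2)$, and their balls contribute $O(\kappa^2)$ to $e_Q(t_0)$. By \eqref{piece}, $|\pi_{t_0}(E\cap\N_{3w}(Z))|\gtrsim\kappa\lambda_{Q,n}$. So for some $D$, the set $Y:=E\cap\N_{3w}(F^*_D)$ has $|P_VY|\gtrsim\kappa r_D^k$, where $V:=(\ker\pi_{t_0})^\perp$. By Lemma \ref{cone}(ii) and $Aw\le\rho_i$,
$$|x-y|\lesssim A|P_V(x-y)|+\rho_i\qquad(x,y\in Y).$$
Lemma \ref{ext} gives an $O(A)$-Lipschitz graph over $V$ from which $Y$ has vertical distance $O(\rho_i)\le r_{n+1,+}$. Also $P_VY$ lies in a ball of radius $5r_D$. As we may assume $M\ge CA$, this shows $\alpha\gtrsim\kappa$. Theorem \ref{main} is now reduced to Proposition \ref{key}.

\section{Eliminating tilted points}\label{tilt}

From now on we assume (a) and (b). All cubes are dyadic subcubes of $I_0$, and $\hat J$ is the parent of $J$. We shall take $C_1:=20a$, where the large integer $a$ is chosen in Section \ref{conclude}. Then $C_2$ is taken large, and finally $\tau$ small. \emph{Implied constants do not depend on $a$, $C_1$ or $C_2$.} By (a), every window has $W_+>A^2W_-$. Put $K_+:=d^k/\tau$. Directly from the definitions,
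\begin{equation}\label{dense}
\text{if }t\in J,\text{ then every $J$-ball of density at least $K_+$ lies in }D_t.
\end{equation}

Let $0<\xi<1/2$ be a constant, to be fixed in the next section. Given a cube $J$, call $y$ \emph{tilted} at scale $s$ if
$$\nu(\{x\in B_J(y,s):|x''-y''|\ge\xi s\})\ge\xi\,\nu(B_J(y,5s)).$$
Let $Z_J$ be the set of points that are tilted at all dyadic scales of at least one window. The next lemma is the only further use of (a).

\begin{lemma}\label{tiltlem}
If $C_2$ is large in terms of $C_1$ and $\xi$, then $\nu(Z_J)\le2/N_0$ for every cube $J$ meeting $G$.
\end{lemma}

\begin{proof}
Fix $t\in G\cap J$, a window $W$, and a ball $D$ of radius $r$ from (a). Write $\ell:=\ell(J)$. As $A\ell\le1$, we can cover $D$ by $O((A\ell)^{-k})$ $J$-balls of radius $Ar$. Fix one of them, and let $Y$ be the set of its points in $D\setminus D_t$ that are tilted at all dyadic scales of $W$. Put $Y_s:=\bigcup_{y\in Y}B_J(y,s)$. By \eqref{dense}, $\nu(Y_{Ar})\lesssim K_+(A\ell r)^k$.

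Let $s\in[4r/\xi,Ar]$ be dyadic. Choose disjoint balls $B_J(y_j,s)$, with $y_j\in Y$, whose fivefold dilates cover $Y_s$. The parts of these balls where $|x''-y_j''|\ge\xi s$ have total mass at least $\xi\nu(Y_s)$. They miss $Y_{\xi s/4d}$, because $Y\subset D$. Thus
$$\nu(Y_{\xi s/4d})\le(1-\xi)\nu(Y_s).$$
Iterating, $\nu(Y)\le A^{-\delta}\nu(Y_{Ar})$ for some $\delta=\delta(\xi,d)>0$. Summing over the $J$-balls, the balls $D$ and the windows, we obtain $\nu(Z_J\setminus D_t)\lesssim N_0A^{-\delta}\tau^{-2}$. The claim follows from this and (b).
\end{proof}

\section{Creating heavy cones}\label{create}

Suppose that the points of a dense ball often see mass at a different height. We show that the ball contains heavy cones. It is essential that their weight $c_0K$ depends on the density $K$ of the ball, and not on the amount $\omega$ of mass that is seen.

\begin{lemma}\label{createlem}
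There are constants $0<c_0,\xi<1/2$ and $R_0$, depending only on $d$, with the following property. Let $B=B_J(z,r)$ have density at least $K$, and let $\rho>0$ and $0<\omega\le1$. Let $S\subset B\setminus Z_J$ have $\nu(S)\ge\nu(B)/2$. Suppose that for each $y\in S$:
\begin{itemize}
\item[(i)] $B_J(y,s)$ has density at most $2K$ for $\rho\le s\le r$;
\item[(ii)] at least $R_0$ windows contained in $[A\rho,r/A]$ each contain an $s$ with
$$\nu(\{x\in B_J(y,4s):|x''-y''|\ge s/2\})\ge\omega K(\ell(J)s)^k.$$
\end{itemize}
Then $Y:=(1+4/A)B\cap\Hv(J,c_0K,[\rho,8dr])$ has $\nu(Y)\gtrsim\omega K(\ell(J)r)^k$.
\end{lemma}

\begin{proof}
We work in the coordinates $\Phi_J$, with $\sigma:=\nu/(K\ell(J)^k)$. Suppose that $\sigma(Y)\le c\omega r^k$ for a small $c$. By \eqref{kernel}, Lemma \ref{cone} applies to $F:=(1+4/A)B\setminus Y$, with $\lambda\sim c_0$ and with $8dr$ in place of $r$. We fix $c_0$ so small that $\sigma(F\setminus F^*)\le r^k/10$.

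Consider the $y\in S$ with $\sigma(Y\cap B_J(y,4s))\ge\omega s^k$ for some $s\in[\rho,r/A]$. By (i) and the covering lemma, they have measure $O(\sigma(Y)/\omega)$. Remove them from $S\cap F^*$. What remains is a set $S_1$ with $\sigma(S_1)\ge r^k/4$.

Apply Lemma \ref{ext} to $F^*$ to get an $O(1)$-Lipschitz $g$, and put $u(p):=\dist(p,(F^*)')$. By Lemma \ref{cone}(ii),
\begin{equation}\label{graph}
|x''-g(x')|\lesssim u(x')+\rho\qquad(x\in F).
\end{equation}
Let $\eps$ be a small constant. Let $y\in S_1$, and let $W$ be one of its windows in (ii). We claim that no point within $\rho$ of $y'$ is an $(\eps,W)$-smooth point of the map $(g,u)$.

Suppose otherwise. Since $\rho\le W_-/A$, the map $(g,u)$ has a linear approximation at $y'$ with error $O(\eps(|h|+W_-))$ for $|h|\le W_+/2\eps$. We have $u\ge0$ and $u(y')=0$, so adding the approximations at $h$ and $-h$ bounds $u$. Thus, for a linear map $T$,
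\begin{equation}\label{approx}
u(y'+h)+|g(y'+h)-g(y')-Th|\lesssim\eps(|h|+W_-).
\end{equation}
By (ii) and the definition of $S_1$, there are $s\in W$ and $x\in F\cap B_J(y,4s)$ with $|x''-y''|\ge s/2$. Now \eqref{graph} and \eqref{approx} give $|T(x'-y')|\ge s/4$. So $|Te|\gtrsim1$ for some unit vector $e$.

Now take any $s\in W$ and a small constant $c'$, with $\eps$ much smaller than $c'$. By \eqref{approx} there is $x\in F^*$ with $x'=y'+c'se+O(\eps s)$. By \eqref{graph} and \eqref{approx}, $|x''-y''|\sim c's$ and $x\in B_J(y,s/2)$. By Lemma \ref{cone}(ii) and (iii), a ball about $x$ whose radius is a small multiple of $c's$ has measure $\gtrsim s^k$. On the other hand, $\sigma(B_J(y,5s))\lesssim s^k$ by (i). So $y$ is tilted at $s$, if the constant $\xi$ is small enough. This contradicts $y\notin Z_J$ and proves the claim.

By (i) and Lemma \ref{cone}(ii), the part of $S_1$ above any ball of radius $O(\rho)$ in $\R^k$ has measure $O(\rho^k)$. By the claim, the measure of the $y\in S_1$ that use a given window $W$ is therefore at most a constant times the Lebesgue measure of the non-smooth points in $B(z',Cr)$. Summing over $W$ with Lemma \ref{diff} gives $R_0\sigma(S_1)\lesssim r^k$. This is false if $R_0$ is large.
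\end{proof}

\section{Survival of heavy cones}\label{survive}

For dyadic $1\le\Lambda\le N_0$, group the windows into consecutive runs of $\Lambda$. The union of a run is a \emph{block of length $\Lambda$}, and $\E_W$ denotes the average over all blocks of a given length.

\begin{definition}[Potential]
Let $S_W(I,K)$ be the set of points of $\Hv(I,c_0K,W)$ that lie in an $I$-ball with radius in $W$ and density at least $K$. Using blocks of length $\Lambda$, put
$$p(I,K,\Lambda):=\E_W\nu(S_W(I,K)),\qquad\Pi(I):=\sup_{0<K\le K_+,\ \Lambda}K^a\Lambda^{-1/2}p(I,K,\Lambda).$$
\end{definition}

In this section and the next we fix a cube $I$ with $\Pi(I)\ge\tau^{2a}$. We also fix $K,\Lambda$ attaining at least half of the supremum, and write $p:=p(I,K,\Lambda)$. For small $\tau$,
\begin{equation}\label{sizes}
K\ge\tau^2/2,\qquad p\ge\Lambda^{-1/2}p\ge\tau^{4a},\qquad\Lambda\le\tau^{-8a}.
\end{equation}
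Consider the pairs $(W,y)$, with $W$ a block of length $\Lambda$ and $y\in S_W(I,K)$. They carry the measure $\m:=\E_W\nu$, of total mass $p$. For each pair, let $s=s(W,y)$ be the largest dyadic $s\in W$ with $f_s(y,I)\ge c_0K$, and put
$$\Psi(J):=f_s(y,J)/f_s(y,I)\qquad(J\subset I).$$
This is a non-negative martingale. It satisfies $\Psi(J)\le\Delta\Psi(\hat J)$, where $\Delta:=2^{kl}$. The pair \emph{survives to $J$} if $\Psi(J')>1/2$ whenever $J\subset J'\subset I$. Put
$$u_0:=2C_0/c_0,\qquad c_1:=1/(12\Delta^2u_0).$$

\begin{lemma}\label{survivelem}
Let $H\ge1$. Let $\mathcal T$ be a family of subcubes of $I$ that contains $I$ and the parent of each of its other members. Suppose that every $J\in\mathcal T$ meets $G$ and has $\Pi(J)\le H\Pi(I)$. Call a cube $J$ \emph{depleted} if $\hat J\in\mathcal T$ and the pairs surviving to $J$ have measure less than $c_1p$. If $a$ is large in terms of $H$, the depleted cubes cover a set of measure at most $(1-c_1)|I|$.
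\end{lemma}

\begin{proof}
Let $J\in\mathcal T$ and $\Psi(J)\ge u$. By \eqref{kernel}, $B_J(y,s)$ has density at least $K_u:=2uK/u_0$, and $y\in S_W(J,K_u)$. Using the bound on $\Pi(J)$ if $K_u\le K_+$, and \eqref{dense} otherwise, we get
\begin{equation}\label{tail}
\m(\Psi(J)\ge u)\le2H(2u/u_0)^{-a}p+1/N_0.
\end{equation}
Put $u_1:=\tau^{-4}$, so that $K_{u_1}>K_+$.

Fix a depth $h\ge1$ and let $t$ be uniform in $I$. Follow the cubes containing $t$ down from $I$, until they leave $\mathcal T$ or reach depth $h$. Call the last cube $J_t$; then $\hat J_t\in\mathcal T$. Let $\tilde\Psi$ be the value of $\Psi$ at the first of these cubes where $\Psi\ge\Delta u_1$, or at $J_t$ if there is none. Thus $\tilde\Psi\le\Delta^2u_1$.

Fix $t$, and pick $t'\in G\cap\hat J_t$. If a pair reaches $\Delta u_1$, then $\Psi\ge u_1$ on a cube containing $\hat J_t$, so $y\in D_{t'}$ by \eqref{dense}. Such pairs have measure at most $1/N_0$. All other pairs have $\tilde\Psi\le\Delta\min(\Psi(\hat J_t),u_1)$. By \eqref{tail},
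$$\int(\tilde\Psi-\Delta u_0)_+\,d\m\lesssim H2^{-a}p+u_1/N_0.$$
By \eqref{sizes}, the left side is at most $c_1p$ when $a$ is large and $\tau$ is small. We average in $t$ and apply Doob's maximal inequality to each pair. This shows that the pairs for which $\Psi$ reaches $2\Delta u_0$ at or before $J_t$ have expected measure at most $c_1p$.

Next stop $\Psi$ at $J_t$ or on leaving the interval $(1/2,2\Delta u_0)$. The stopped value has mean $1$ and is at most $2\Delta^2u_0$. It therefore exceeds $1/2$ with probability at least $3c_1$. Subtracting the pairs that leave through the top, we see that those surviving to $J_t$ have expected measure at least $2c_1p$. This measure is never more than $p$, so it is at least $c_1p$ with probability at least $c_1$. In that event $t$ lies in no depleted cube of depth at most $h$. Let $h\to\infty$.
\end{proof}

\section{Regeneration of heavy cones}\label{regen}

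All the pairs might die in a single step. We now show that even then the potential drops by only a constant factor.

\begin{lemma}\label{regenlem}
There is $0<\theta<1$, depending only on $d$, such that the following holds for all large $a$. If $J\subsetneq I$ meets $G$, and the pairs surviving to $\hat J$ have measure at least $c_1p$, then $\Pi(J)\ge\theta\Pi(I)$.
\end{lemma}

\begin{proof}
Write $\ell:=\ell(J)$ and $c_2:=c_0/2C_0$. Call $y$ \emph{shadowed} at $s$ if
$$\nu(\{x\in B_J(y,2s):|x''-y''|\ge s\})\ge c_2K(\ell s)^k.$$
If $(W,y)$ survives to $\hat J$, then $y$ is shadowed at $s(W,y)$, by \eqref{kernel} and \eqref{persist}.

Let $i\ge0$ be an integer and $W$ a block. Call $B_J(z,r)$ an \emph{$(i,W)$-ball} if $r\in W$, its density is at least $2^iK$, and
\begin{equation}\label{adm}
|z-y_0|_J+r\le10^is/A
\end{equation}
for some $s\in W$ and some $y_0$ shadowed at $s$. Let $U^i_W$ be the union of these balls, and put $q(i,\Lambda'):=\E_W\nu(U_W^i)$, using blocks of length $\Lambda'$.

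\emph{Step 1: there are many $(0,W)$-balls.} Put $R_1:=4+\lceil1/c_2\rceil$, and let $R$ be a large dyadic constant. Let $W^*$ be a block of length $R\Lambda$. For each $y$, count the blocks $W\subset W^*$ for which $(W,y)$ survives to $\hat J$. The count is at most $R$, and its mean over $W^*$ and $y$ is at least $Rc_1p$. It vanishes outside $S_{W^*}(I,K)$, and $p(I,K,R\Lambda)\le2R^{1/2}p$ by the choice of $K,\Lambda$. So for large $R$, the count is at least $R_1$ on a set of mean measure at least $c_1p/2$.

We claim that each such $y$ lies in $U^0_{W^*}$. Let $s_1>\dots>s_{R_1}$ be the scales $s(W,y)$ from $R_1$ of its blocks, so that $s_3\le s_1/A^2$. The last of these blocks contains the radius $r$ of an $I$-ball that contains $y$ and has density at least $K$. Put $u:=\ell(I)/\ell$.

If $ur\le s_3$, then \eqref{persist} gives a $(0,W^*)$-ball containing $y$, with $y_0=y$ and $s=s_1$ in \eqref{adm}.

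If $ur>s_3$, then for $4\le j<R_1$ we have $2\le s_3/s_j<u$. So there is a cube $J_j$ with $\hat J\subset J_j\subset I$ and $\ell(J_j)s_j=\ell s_3$. By survival, $f_{s_j}(y,J_j)\ge c_0K/2$. By \eqref{kernel} and \eqref{persist}, the part of $B_J(y,s_3)$ where $s_j<|x''-y''|\le2s_j$ has mass at least $c_2K(\ell s_3)^k$. These parts are disjoint. Hence $B_J(y,s_3)$ has density at least $K$, and it is a $(0,W^*)$-ball. We have proved that
\begin{equation}\label{start}
q(0,R\Lambda)\ge c_1p/2.
\end{equation}

\emph{Step 2: an extremal density and length.} Take a small constant $\eps$, then a large dyadic constant $R'$, and then a large constant $a_1$. We require $a\ge a_1+1$. Among all $i\ge0$ with $2^iK\le K_+$ and all lengths $\Lambda'$, choose those that maximise $2^{a_1i}\Lambda'^{-1/2}q(i,\Lambda')$. Write $q:=q(i,\Lambda')$. By \eqref{start},
\begin{equation}\label{extremal}
2^{a_1i}\Lambda'^{-1/2}q\gtrsim\Lambda^{-1/2}p.
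\end{equation}
By \eqref{sizes} we have $2^i\le\tau^{-4}$, and then $\Lambda'^{-1/2}q\ge\tau^{9a}$. In particular $10^{i+1}\le\sqrt A$, $R'\Lambda'\le N_0$ and $1/N_0\le\tau q$. Maximality and \eqref{dense} give
$$q(i,R'\Lambda')\le R'^{1/2}q,\qquad q(i+1,R'\Lambda')\le2^{-a_1}R'^{1/2}q+1/N_0.$$

From now on $W$ has length $\Lambda'$, and $W^*\supset W$ has length $R'\Lambda'$. Call $y\in U^i_W$ \emph{good} if $y\notin Z_J\cup U^{i+1}_{W^*}$, and if $y\in U^i_{W'}$ for at least $R_0+2$ blocks $W'\subset W^*$ of length $\Lambda'$ lying below $W$. Call it \emph{bad} otherwise. A point can fail the second condition for at most $R_0+2$ blocks $W\subset W^*$, and it then lies in $U^i_{W^*}$. By Lemma \ref{tiltlem}, the mean measure of the bad points is at most
$$\frac2{N_0}+q(i+1,R'\Lambda')+\frac{R_0+2}{R'}\,q(i,R'\Lambda')\le\eps q.$$

\emph{Step 3: new heavy cones.} Let $B=B_J(z,r)$ be an $(i,W)$-ball containing a good point $y$, and put $\rho:=W^*_-$. Consider $10B$ and the balls $B_J(y,s)$ with $\rho\le s\le r$. They have radii in $W^*$, and they satisfy \eqref{adm} with $i+1$ in place of $i$. Since $y\notin U^{i+1}_{W^*}$, their densities are less than $2^{i+1}K$.

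For each $W$, use the covering lemma to select such balls $B$ with the $2B$ disjoint and the $10B$ covering the good points. Give $B$ the weight $2^iK(\ell r)^k$, which is at most $\nu(B)$ and is $\gtrsim\nu(10B)$. The mean total weight is $\gtrsim q$. The balls in which more than half of the mass is bad account for at most $2\eps q$ of it. We discard them; as $\eps$ is small, the mean total weight is still $\gtrsim q$.

To each remaining ball we apply Lemma \ref{createlem}, with $2^iK$ in place of $K$, with $\omega:=2^{-i}c_2$, and with $S$ the set of good points of $B$. We have just checked (i). For (ii), omit the highest and the lowest of the blocks $W'$; the others lie in $[A\rho,r/A]$. By \eqref{adm}, each of them contains an $s$ such that $y$ is within $J$-distance $s/\sqrt A$ of a point shadowed at $s$. This gives (ii).

Put $K':=2^iK(1+4/A)^{-k}$. The ball $(1+4/A)B$ has density at least $K'$, and $8dr\in W$ by \eqref{adm}. So the sets $Y$ given by the lemma lie in $S_{W^*}(J,K')$. For fixed $W$ they are disjoint. Averaging over $W$, we obtain $p(J,K',R'\Lambda')\gtrsim2^{-i}q$. For small $\tau$ we have $(1+4/A)^{ka}\le2$. Hence, by \eqref{extremal},
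$$\Pi(J)\gtrsim K^a2^{(a-1)i}\Lambda'^{-1/2}q\gtrsim K^a\Lambda^{-1/2}p\ge\Pi(I)/2.\qedhere$$
\end{proof}

\section{Conclusion of the argument}\label{conclude}

Choose an integer $m$ with $(1-c_1)^m<1/4\Delta$, and then $b$ with $2^b\theta^m>2$. Put $H:=2^{b+1}\theta^{-m}$. None of these depends on $a$. We can therefore now fix $a\ge b+2$ large enough for Lemmas \ref{survivelem} and \ref{regenlem}.

Suppose that Proposition \ref{key} fails. By \eqref{kernel}, $\Hv(I_0,\tau,W)\subset S_W(I_0,\tau/C_0)$ for every window $W$. So $\Pi(I_0)\ge(\tau/C_0)^a\tau$. Put $\beta(J):=|G\cap J|/|J|$. As $\Pi$ is bounded, there is a cube $I_*$ whose values $\Pi_*:=\Pi(I_*)$ and $\beta_*:=\beta(I_*)$ satisfy
\begin{equation}\label{best}
\Pi(J)\beta(J)^b\le2\Pi_*\beta_*^b\quad\text{for all cubes }J.
\end{equation}
Taking $J=I_0$ shows that $\beta_*>0$ and, for small $\tau$, that $\theta^m\Pi_*\ge\tau^{2a}$.

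Call $J\subset I_*$ \emph{live} if $\beta_*/2<\beta(J')<2\beta_*$ whenever $J\subset J'\subset I_*$. Live cubes meet $G$, and they have $\Pi\le2^{b+1}\Pi_*$ by \eqref{best}. The \emph{chain} of $t\in I_*$ consists of the cubes containing $t$, from $I_*$ down to and including the first one that is not live, if there is one.

We construct families $\mathcal F_0,\dots,\mathcal F_m$ of disjoint live cubes, with $\Pi\ge\theta^j\Pi_*$ on $\mathcal F_j$. Let $\mathcal F_0:=\{I_*\}$. Given $I\in\mathcal F_j$ with $j<m$, apply Lemma \ref{survivelem} to the family of live subcubes of $I$. Put into $\mathcal F_{j+1}$ those maximal depleted cubes that are live. By Lemma \ref{regenlem}, $\Pi(J)\ge\theta^{j+1}\Pi_*$ for every $J\subsetneq I$ that meets $G$, has a live parent, and is not strictly inside a depleted cube. This includes the new members of $\mathcal F_{j+1}$.

The cubes of $\mathcal F_m$ cover at most $(1-c_1)^m|I_*|<|I_*|/4\Delta$. For $t$ outside them,
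\begin{equation}\label{chain}
\Pi(J)\ge\theta^m\Pi_*\quad\text{for every $J$ in the chain of $t$ that meets }G.
\end{equation}

The martingale $\beta$, stopped at the end of the chain, has mean $\beta_*$ and is at most $2\Delta\beta_*$. So its limit exceeds $\beta_*/2$ on a set of measure at least $|I_*|/4\Delta$. By the Lebesgue density theorem, almost every $t$ with an infinite chain lies in $G$. We can thus find a $t$ that satisfies \eqref{chain} and falls under one of the following two cases.

\emph{The chain ends at a cube $J$ with $\beta(J)\ge2\beta_*$.} Then $\Pi(J)\beta(J)^b\ge2^b\theta^m\Pi_*\beta_*^b$, which contradicts \eqref{best}.

\emph{The chain is infinite and $t\in G$.} For $y\notin D_t$, the continuous density of $\pi_t\nu$ at $\pi_ty$ is $O(1/\tau)$. The windows contain only finitely many dyadic $s$, and $f$ is uniformly continuous. So for a small enough $J$ in the chain, $\sum_sf_s(y,J)\lesssim1/\tau$ for all $y\notin D_t$, the sum being over those $s$. By \eqref{chain}, $\Pi(J)\ge\tau^{2a}$. Choose $K,\Lambda,p$ for $J$ as in Section \ref{survive}. By \eqref{sizes}, each $y\notin D_t$ lies in $\Hv(J,c_0K,W)$ for only $O(\tau^{-3})$ blocks $W$. Hence
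$$p\lesssim\frac1{N_0}+\frac{\tau^{-3}\Lambda}{N_0}\lesssim\tau^{12a-3},$$
which contradicts \eqref{sizes}.

This proves Proposition \ref{key}, and with it Theorems \ref{main} and \ref{flat}.

\end{document}
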